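\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{im}

\title{Rigidity of the period mapping in a sharp exponential range}
\author{Claude}
\date{Autonomous unpublished manuscript}

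\begin{document}
\maketitle

\begin{abstract}
Farb proved that for $g\ge3$ and $h\le g$ the period mapping is the only nonconstant holomorphic map $\M_{g,n}\to\A_h$. Morris extended the classification to $h\le 2g-1$. We classify all families of $h$-dimensional polarized abelian varieties over $\M_{g,n}$ for $h<\min\{4^{g-2},(3^g-1)/2\}$. Each is the product of a constant factor and the Jacobian tensored with a positive definite lattice. For $g\ge 8$ the bound is $(3^g-1)/2$, and the Weil representation of $\Sp(2g,\F_3)$ shows that it is sharp.
\end{abstract}

\section{Introduction}

Let $\M_{g,n}$ be the moduli orbifold of genus $g$ curves with $n$ ordered marked points. Let $\A_h$ be the moduli orbifold of $h$-dimensional principally polarized abelian varieties. A \emph{family} of dimension $h$ over $\M_{g,n}$ means a holomorphic family of $h$-dimensional polarized abelian varieties over the orbifold $\M_{g,n}$. Equivalently, it is a polarized variation of $\Z$-Hodge structure of rank $2h$ and type $\{(-1,0),(0,-1)\}$. Principally polarized families are the same as holomorphic orbifold maps $\M_{g,n}\to\A_h$.

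Let $J$ be the family of Jacobians. For a positive definite integral lattice $L$, let $J\otimes L$ be the family whose fibre at a curve $X$ has polarized Hodge structure $H_1(X;\Z)\otimes L$. Call a family \emph{standard} if it is isomorphic, as a polarized family, to
\[
(J\otimes L)\times A_0
\]
with $A_0$ a fixed polarized abelian variety. Either factor may be zero. The polarization is principal exactly when $L$ is unimodular and $A_0$ is principally polarized.

\paragraph{Previous results.}
Let $g\ge3$. Farb \cite{Farb} proved that $J$ is the only nonconstant holomorphic map $\M_{g,n}\to\A_h$ with $h\le g$. The best classification in the literature is due to Morris \cite{Morris}, who also treats $g=2$: for $h\le 2g-1$, every nonconstant map is $J\times A_0$. Morris asks how one could reach a range exponential in $g$; see also McMullen's question in \cite[Question 4.5]{FarbSurvey}.

On the group-theoretic side, following \cite{FH,Korkmaz,KSZZ}, Brevidelli \cite{Brev} studies surfaces with at most one boundary component. He proves that nonseparating Dehn twists act unipotently in every representation of dimension at most $g(g-1)$, and he describes the ``order-2 unipotent'' representations. Combined with the Hodge theory in \S\ref{sec:red}, his results would show that families are standard when $n\le1$ and $h\le g(g-1)/2$.

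\paragraph{New results.}
Put
\[
h_0(g)=\min\Big\{4^{g-2},\ \frac{3^g-1}{2}\Big\}.
\]
Thus $h_0(g)=(3^g-1)/2$ for $g\ge8$.

\begin{mainthm}\label{A}
Let $g\ge3$, $n\ge0$ and $h<h_0(g)$. Every family of dimension $h$ over $\M_{g,n}$ is standard. In particular, every holomorphic orbifold map $\M_{g,n}\to\A_h$ has the form $(J\otimes L)\times A_0$ with $L$ positive definite and unimodular.
\end{mainthm}

The largest values of $h$ covered are as follows.
\[
\begin{array}{l|rrrrrrr}
g&4&5&6&7&8&9&10\\\hline
\text{Morris}&7&9&11&13&15&17&19\\
g(g-1)/2&6&10&15&21&28&36&45\\
\text{Theorem \ref{A}}&15&63&255&1023&3279&9840&29523
\end{array}
\]

\begin{mainthm}\label{B}
For $g\ge3$ and $n\ge0$ there is a nonstandard family of dimension $(3^g-1)/2$ over $\M_{g,n}$. For odd $g$ it can be taken principally polarized. For even $g$ there is a principally polarized nonstandard family of dimension $(3^g+3)/2$.
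\end{mainthm}

So Theorem \ref{A} is sharp for every $g\ge8$. For orbifold maps to $\A_h$ it is sharp for odd $g\ge9$, and within $2$ of sharp for even $g\ge8$. The examples are isotrivial with nontrivial monodromy. Their products with $J$ are nonconstant and nonstandard, and have dimension only $g$ larger. We make no claim of sharpness for the underlying maps of coarse spaces, or for $g\le7$. For $g=3$ our range is Farb's, and Morris's theorem is stronger.

Theorem \ref{A} comes from a result on representations. Let $S$ be a compact connected oriented surface, and let $\Mod(S)$ be its mapping class group relative to the boundary. In a finite-dimensional representation of $\Mod(S)$, write $T_a$ for the action of the Dehn twist about a curve $a$. Write $N_a$ for the logarithm of the unipotent part of $T_a$. Call the representation \emph{admissible} if
\[
N_aN_b=0\quad\text{whenever $a,b$ are nonseparating curves that are disjoint or equal.}
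\]
Unipotent admissible representations are Brevidelli's order-2 unipotent representations. The \emph{twist eigenvalues} of a representation are the eigenvalues of $T_a$ for $a$ nonseparating.

\begin{mainthm}\label{C}
Let $S$ have genus $g\ge3$ and any number of boundary components. Let $V$ be a real admissible representation of $\Mod(S)$ whose twist eigenvalues have absolute value $1$. If $\dim V\le 2h_0(g)-2$, then nonseparating Dehn twists act unipotently on $V$.
\end{mainthm}

\begin{maincor}\label{D}
\begin{enumerate}
\item For $g\ge3$, every nontrivial finite-dimensional unitary representation of $\Mod(S)$ has dimension at least $h_0(g)$. For $g\ge8$ the minimum is exactly $(3^g-1)/2$.
\item For $g\ge4$ and $h<h_0(g)$, every nonconstant holomorphic orbifold map $\M_{g,n}\to\M_{h,m}$ is a forgetful map.
\end{enumerate}
\end{maincor}

Part (2) was proved for $h\le3\cdot2^{g-3}$ by De Pool and Souto \cite{DPS}.

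\paragraph{Method.}
As in Franks--Handel \cite{FH} and Korkmaz \cite{Korkmaz}, we induct on the genus by passing to eigenspaces of twists. The new point is to keep track of a boundary twist with eigenvalue different from $1$. This property passes to \emph{every} subquotient, so the induction is multiplicative. Removing a handle either produces four composition factors, or forces one of two rigid structures. The harder of these is governed by the Temperley--Lieb relations (cf.\ Jones \cite{Jones}). The passage from monodromy to families follows Hain's argument in \cite[\S3]{Farb}.

\section{Reduction of Theorem \ref{A} to Theorem \ref{C}}\label{sec:red}

\subsection{Conventions}

Curves are simple and closed. Representations are finite-dimensional, and complex unless stated otherwise. We use the braid, chain and lantern relations \cite{FM}.

A \emph{$k$-system} is an ordered set of $k$ disjoint curves with connected complement. A \emph{good triple} is an ordered triple of interior curves bounding a pair of pants with connected complement. A \emph{handle} is an ordered pair of curves meeting once. By change of coordinates \cite[\S1.3]{FM}, $\Mod(S)$ acts transitively on $k$-systems, on good triples, and on $k$-tuples of disjoint handles. The twists of a handle give an action of the braid group $B=B_3$. Thus $g$ disjoint handles give an action of $B^g$, whose isomorphism class is invariant under permuting the factors.

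For $g\ge2$ we use two generating sets.
\begin{itemize}
\item[(G1)] $\Mod(S)$ is generated by twists about finitely many nonseparating curves $c_i$ that pairwise meet at most once and whose intersection graph is a tree \cite[\S4.4]{FM}.
\item[(G2)] For $a$ nonseparating, $\Mod(S)$ is generated by the twists about curves meeting $a$ once.
\end{itemize}
To deduce (G2), take $a=c_1$. If $c=c_i$ is disjoint from or equal to $a$, choose $b$ meeting each of $a,c$ once. Then $T_c(b)$ meets $a$ once, and $T_c=T_bT_{T_c(b)}T_b^{-1}$.

Let $H$ be the integral first homology of the closed surface obtained by capping $S$. We choose the sign of the intersection form so that $T_cx=x+\langle c,x\rangle c$.

\subsection{The unipotent case}

For at most one boundary component and $g\ge3$, the next lemma also follows from \cite[Theorems B and C]{Brev}.

\begin{lemma}\label{unip}
Let $g\ge2$. An irreducible admissible representation $V$ in which nonseparating twists are unipotent is trivial or isomorphic to $H_\C$.
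\end{lemma}

\begin{proof}
Suppose $V$ is nontrivial, so that it has no nonzero invariant vector. The generators in (G1) act as $1+N_i$, with $N_i\ne0$. For adjacent $i,j$ the braid relation reads
\[
N_i+N_iN_jN_i=N_j+N_jN_iN_j .
\]
A tree has no triangles, so each $c_k$ is disjoint from or equal to one of $c_i,c_j$. Hence every $N_k$ kills the image of this operator, and the operator is zero. Thus $N_iN_jN_i=-N_i$.

Root the tree at $c_1$ and choose $0\neq v_1\in\im N_1$. When $j$ is a child of $i$, put $v_j=N_jv_i$ and orient $c_j$ so that $\langle c_j,c_i\rangle=1$. Then $N_kv_j=\langle c_k,c_j\rangle v_k$ for all $j,k$. If $\sum x_j[c_j]=0$ in $H_\C$, then $\sum x_jv_j$ is invariant and hence zero. The classes $[c_j]$ span $H_\C$, so $[c_j]\mapsto v_j$ defines a nonzero equivariant map $H_\C\to V$. It is an isomorphism by irreducibility.
\end{proof}

Let $S$ have genus $g\ge3$ and $n$ boundary components. Then $\Mod(S)$ surjects onto $\pi_1^{\rm orb}(\M_{g,n})$, so it acts on the lattice $V_\Z$ of any family. The orbifold $\M_{g,n}$ has a finite Galois cover by a smooth quasiprojective variety. We may therefore use three theorems on polarized integral variations of Hodge structure \cite[(6.1), (7.22), (7.25)]{Schmid}.
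\begin{itemize}
\item Over a punctured disc the monodromy is quasi-unipotent. For a family of abelian varieties, the logarithm of its unipotent part has square zero.
\item Over a quasiprojective base, the invariants form a constant sub-Hodge structure. This is the theorem of the fixed part.
\item Over a quasiprojective base, the monodromy representation is semisimple.
\end{itemize}

\begin{proposition}\label{hodge}
The monodromy of any family over $\M_{g,n}$ is admissible, and its twist eigenvalues are roots of unity. If they all equal $1$, the family is standard. This holds in every dimension $h$.
\end{proposition}

\begin{proof}
Let $a,b$ be disjoint, nonisotopic, nonseparating curves. Smoothing the nodes of the stable curve obtained by pinching them gives maps from a punctured disc to $\M_{g,n}$ with monodromies $T_a$, $T_b$ and $T_aT_b$. So $T_a$ is quasi-unipotent and
\[
N_a^2=N_b^2=(N_a+N_b)^2=0 .
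\]
Since $N_a$ and $N_b$ commute, $N_aN_b=0$.

Now suppose $T_a$ is unipotent. By semisimplicity and Lemma \ref{unip}, $V_\C$ is a sum of copies of $H_\C$ and of the trivial representation.

The augmentation ideal of $\Z[\Mod(S)]$ surjects onto $\End(H)$. Indeed, let $x,y$ belong to a symplectic basis, and choose a primitive $z$ pairing to $\pm1$ with both. Then $(T_x-1)(T_z-1)(T_y-1)$ is the map $u\mapsto\pm\langle y,u\rangle x$, and these maps span $\End(H)$.

An element of this ideal that acts as the identity on $H$ acts on $V_\C$ as the projection to the $H_\C$-isotypic part. Hence $V_\Z=V'\oplus V_0$, where $V_0$ is the lattice of invariants and $V'$ is a module over the matrix ring $\End(H)$. By Morita equivalence, evaluation is an isomorphism
\[
H\otimes L\longrightarrow V',\qquad L=\Hom_{\Mod(S)}(H,V_\Z).
\]
By Schur's lemma $V'$ and $V_0$ are orthogonal, and the polarization on $V'$ is the tensor product of the intersection form with an integral symmetric form on $L$.

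By the theorem of the fixed part, $V_0$ is a constant Hodge structure. Also $L$ carries a constant Hodge structure of weight $0$ for which evaluation is a morphism. Since $H\otimes L$ has only the types $(-1,0)$ and $(0,-1)$, the structure on $L$ has type $(0,0)$. Positivity of the polarization shows that $L$ is positive definite.
\end{proof}

Theorem \ref{A} follows from Proposition \ref{hodge} and Theorem \ref{C} applied to $V_\R$. The next three sections prove Theorem \ref{C}.

\section{Charged representations}

\begin{definition}
A nonzero admissible representation $W$ of $\Mod(S)$ is \emph{charged} if, for some boundary component $\partial$, the operator $T_\partial$ has a single eigenvalue $\theta$, and $\theta\ne1$. We call $\theta$ the \emph{charge}, and the genus of $S$ the \emph{genus} of $W$.
\end{definition}

Admissibility passes to subquotients and to restrictions to subsurfaces. This has two consequences, which we use constantly.
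\begin{itemize}
\item Let $V$ be admissible of genus $g$, with a twist eigenvalue $\lambda\ne1$. The generalized eigenspace $V_\lambda$ of $T_a$ is a representation for the surface cut along $a$. It is charged, of genus $g-1$ and charge $\lambda$.
\item Let $W$ be charged, and let $S'\subset S$ have $\partial$ as a boundary component. Every nonzero $\Mod(S')$-subquotient of $W$ is charged, with the same charge. In particular, a nonzero joint generalized eigenspace of a $k$-system is charged of genus $g-k$.
\end{itemize}

If $g\ge2$, there is a four-holed sphere in $S$ with boundary $\partial,a,b,c$ and connected complement. With suitable labels its lantern relation is
\begin{equation}\label{lantern}
T_\partial T_aT_bT_c=T_{a'}T_{b'}T_{c'} .
\end{equation}
Here $a'$ separates $\partial,a$ from $b,c$ within the sphere, and similarly for $b',c'$. The six curves other than $\partial$ are nonseparating.

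\begin{lemma}\label{basic}
Let $W$ be charged, of genus $g\ge2$ and charge $\theta$. Then:
\begin{enumerate}
\item[(i)] $\theta^{\dim W}=1$;
\item[(ii)] $W$ has at least two twist eigenvalues;
\item[(iii)] $\dim W\ge4$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), take determinants in \eqref{lantern}.

For (ii), suppose $\lambda$ is the only twist eigenvalue. Then $T_u=\lambda(1+N_u)$ for every nonseparating $u$. Multiply \eqref{lantern} on the right by $N_a$. Admissibility gives $T_\partial N_a=N_a$, so $N_a=0$. All nonseparating twists then act as $\lambda$, and \eqref{lantern} gives $T_\partial=1$, a contradiction.

For (iii), every representation of dimension at most $2g-1$ has abelian image \cite[Theorem 1]{Korkmaz}. In that case \eqref{lantern} again gives $T_\partial=1$.
\end{proof}

\begin{lemma}[Trichotomy]\label{tri}
Let $W$ be charged of genus $g\ge2$. Let $S'$ be the complement of a regular neighbourhood of a handle $(a,b)$. At least one of the following holds.
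\begin{itemize}
\item[\rm(L)] $W$ has length at least $4$ as a $\Mod(S')$-module.
\item[\rm(C)] There are exactly three twist eigenvalues, and all $3^g$ possible joint eigenvalues of a $g$-system occur.
\item[\rm(TL)] Nonseparating twists are diagonalizable with two eigenvalues $\alpha$ and $\beta=q\alpha$. The projections $p_u$ to their $\beta$-eigenspaces satisfy
\[
p_up_vp_u=\tau p_u,\qquad \tau=-q/(q-1)^2,
\]
whenever $u,v$ meet once.
\end{itemize}
\end{lemma}

\begin{proof}
Assume (L) fails. Take a composition series of $W$ under $B\times\Mod(S')$, with factors $\sigma_i\boxtimes W_i$. Then $\sum\dim\sigma_i\le3$. The minimal polynomial $\mu$ of $T_a$ divides the product of the characteristic polynomials of the $\sigma_i(T_a)$. By Lemma \ref{basic}(ii), $\deg\mu$ is $2$ or $3$.

\emph{Suppose $\deg\mu=3$.} Then $\mu$ equals that product. If there is more than one factor, the bottom or the top $\sigma_i$ is a character, sending $T_a$ and $T_b$ to some $\gamma$. Put $P(t)=\mu(t)/(t-\gamma)$, so $P(T_a)\ne0$. In the two cases we have, respectively,
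\[
(T_b-\gamma)P(T_a)=0\qquad\text{or}\qquad P(T_a)(T_b-\gamma)=0 .
\]
By change of coordinates, the same identity holds for every $b$ meeting $a$ once. By (G2), $\im P(T_a)$ is a subrepresentation in the first case, and $W/\ker P(T_a)$ is a quotient representation in the second. It is nonzero and has the single twist eigenvalue $\gamma$, contradicting Lemma \ref{basic}(ii).

So there is one factor, and $W|_B$ is a direct sum of copies of a three-dimensional irreducible $\sigma$. Hence $W|_{B^g}$ is a direct sum of copies of $\sigma^{\boxtimes g}$. Admissibility, applied to curves in two different handles, forces $\sigma(T_a)$ to be diagonalizable. Since $\deg\mu=3$, case (C) holds.

\emph{Suppose $\deg\mu=2$.} The roots are distinct by Lemma \ref{basic}(ii). Both eigenspaces of $T_a$ are $\Mod(S')$-modules, so one of them is irreducible. Call its eigenvalue $\beta$ and the other eigenvalue $\alpha$. Substituting $T_u=\alpha(1+(q-1)p_u)$ in the braid relation gives
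\[
p_ap_bp_a-\tau p_a=p_bp_ap_b-\tau p_b .
\]
The image of this operator lies in the $\Mod(S')$-module $p_aW\cap p_bW$. If it is nonzero, irreducibility gives $p_aW=p_bW$. This then holds for every $b$ meeting $a$ once. By (G2), $p_aW$ is a subrepresentation with one twist eigenvalue, which is impossible. So (TL) holds.
\end{proof}

The next lemma handles (TL) when $q=-1$.

\begin{lemma}\label{spin}
Let $W$ be charged of genus $g\ge2$, and suppose $T_a^2$ is scalar for $a$ nonseparating. Then
\[
\dim W\ge2^{g-1}(2^g-1)\ge6\cdot4^{g-2}.
\]
\end{lemma}

\begin{proof}
By restricting to a subsurface, assume $S$ has exactly one boundary component besides $\partial$. By passing to an irreducible subrepresentation, assume $T_\partial=\theta$. Let $\Sigma$ be $S$ with $\partial$ capped by a disc.

The disc-pushing group $\Pi=\pi_1(UT\Sigma)$ is normal in $\Mod(S)$. It is a central extension of $\pi_1(\Sigma)$ by $\langle T_\partial\rangle$ \cite[\S4.2]{FM}. A nonseparating simple loop has a lift $T_uT_{u'}^{-1}$ with $u,u'$ disjoint and nonseparating. This lift has square $1$ on $W$.

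Choose a free basis $x_1,\dots,x_{2g}$ of $\pi_1(\Sigma)$ consisting of simple loops that meet only at the base point. For $i\ne j$, one of $x_ix_j^{\pm1}$ is conjugate to a nonseparating simple loop. So the images of the $x_i$ in $\mathrm{PGL}(W)$ have square $1$ and commute. Commutators in $\Pi$ therefore define a bilinear pairing on $H_1(\Sigma;\F_2)$ with values in $\{\pm1\}$. It is $\Sp(2g,\F_2)$-invariant, so it is trivial or is the intersection pairing.

In either case, the elements $T_aT_{a'}^{-1}$ and $T_bT_{b'}^{-1}$ from \eqref{lantern} commute on $W$. Hence $T_{a'}$ and $T_{b'}$ commute. Squaring $T_{a'}T_{b'}=\theta T_aT_bT_cT_{c'}^{-1}$ gives $\theta^2=1$, so $\theta=-1$.

Now every lift of a nonseparating simple loop has square $1$ on $W$. So $\Pi$ acts through an elementary abelian $2$-group. Its characters on $W$ are classes in $H^1(UT\Sigma;\F_2)$ that are nonzero on the fibre, that is, spin structures. They form a $\Mod(S)$-invariant set. Spin structures correspond equivariantly to quadratic refinements of the intersection form \cite{Johnson}. These form two orbits, of sizes $2^{g-1}(2^g\pm1)$.
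\end{proof}

\section{The Temperley--Lieb case}

For a representation $W$ of genus $g$, let $w_k(W)$ be the dimension of the joint generalized eigenspace of a $k$-system for the eigenvalues $(1,\dots,1)$. In particular $w_0(W)=\dim W$. Put
\[
s(W)=\sum_{k=0}^g w_k(W).
\]

\begin{proposition}\label{TL}
Let $W$ be charged of genus $g\ge3$, and suppose {\rm(TL)} holds with $q\ne-1$. Then the twist eigenvalues are $1$ and a primitive cube root of unity. Moreover,
\[
\dim W\ge3^g,\qquad s(W)\ge\frac{3^{g+1}-1}{2}.
\]
\end{proposition}

\begin{proof}
Note that $q^2\neq1$ and $\tau\ne0$. For a $2$-system $(a,b)$, Lemma \ref{basic}(ii) applied to $p_aW$ gives
\begin{equation}\label{both}
p_ap_b\ne0,\qquad p_a(1-p_b)\ne0 .
\end{equation}

\medskip\noindent\emph{Step 1: the chain relation.}
Choose a two-holed torus $Y\subset S$ with boundary $d,e$ and connected complement. It is a regular neighbourhood of a chain $a,\ell,b$. Then $(a,b)$ is a $2$-system and $(a,b,d)$ is a good triple. The chain relation gives
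\[
Z:=(T_aT_\ell T_b)^4=T_dT_e=\alpha^2q^{\nu},\qquad \nu:=p_d+p_e .
\]
Since $1,q,q^2$ are distinct, $\nu$ is a polynomial in $Z$.

A composition factor $X$ of $W$ under the algebra generated by $p_a,p_\ell,p_b$ has one of three types.
\begin{itemize}
\item \emph{Type 0:} $p_\ell=0$. Then $p_a=p_b=0$, $\dim X=1$ and $Z=\alpha^{12}$.
\item \emph{Type 1:} $p_\ell\neq0$ and $p_ap_b=0$. For $0\ne v\in p_\ell X$, the vectors $v,p_av,p_bv$ span $X$. Here $Z=\alpha^{12}q^4$.
\item \emph{Type 2:} $p_ap_b\ne0$. For $0\ne v\in p_ap_bX$, the vectors $v,p_\ell v$ span $X$. Here $p_a=p_b$ and $Z=\alpha^{12}q^6$.
\end{itemize}
Indeed, the relations determine the action on the listed vectors. So factors of types 1 and 2 are quotients of explicit modules of dimensions $3$ and $2$. On the first, $\alpha^{-3}T_aT_\ell T_b$ has eigenvalues $q$ and $\pm\sqrt{-1}\,q$. On the second, its eigenvalues are the two square roots of $-q^3$. This gives the values of $Z$. In both modules each of the three projections has rank one, and any proper submodule is killed by all three. It follows that the first is simple unless $\tau=1/2$, and the second is simple unless $\tau=1$.

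By \eqref{both}, types 1 and 2 both occur. The operator $\nu$ acts on factors of type $k$ by a scalar $\nu_k\in\{0,1,2\}$, and
\begin{equation}\label{chain}
\alpha^{10}q^4=q^{\nu_1},\qquad \alpha^{10}q^6=q^{\nu_2}.
\end{equation}
Thus $q^{2+\nu_1-\nu_2}=1$. Since $q^2\ne1$, there are four cases:
\[
\begin{array}{c|cccc}
&\text{(I)}&\text{(II)}&\text{(III)}&\text{(IV)}\\\hline
(\nu_1,\nu_2)&(0,2)&(1,0)&(2,1)&(2,0)\\
\text{constraint}&\text{none}&q^3=1&q^3=1&q^2=-1
\end{array}
\]
On $p_ap_bW$ the diagonalizable operator $\nu$ equals $\nu_2$. By change of coordinates, every good triple $(u,v,w)$ therefore satisfies
\begin{align}
p_up_vp_w&=p_up_v &&\text{in case (I)},\label{rule2}\\
p_up_vp_w&=0 &&\text{in cases (II) and (IV)}.\label{rule0}
\end{align}

\medskip\noindent\emph{Step 2: the lantern relation.}
Since $g\ge3$, there is a four-holed sphere with boundary $c_1,\dots,c_4$ in the interior of $S$ and with connected complement. Write its lantern relation as
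\[
T_{c_1}T_{c_2}T_{c_3}T_{c_4}=T_xT_yT_z,
\]
where $x$ separates $c_1,c_2$ from $c_3,c_4$. Each of $x,y,z$ forms a good triple with the two boundary curves on either side of it. Any three boundary curves form a $3$-system. So does one of $x,y,z$ together with one boundary curve from each side; an example is $(x,c_1,c_3)$.

Say that a pattern in $\{0,1\}^3$ \emph{occurs} if it is a joint eigenvalue of the three projections of a $3$-system. This does not depend on the $3$-system.

Let $X$ be a composition factor of $W$ under the seven twists of this lantern. Each $p_{c_r}$ acts on $X$ as $0$ or $1$. Let $j$ be the number acting as $1$. The action on $X$ is generated by the two idempotents $p_x,p_y$, so $\dim X\le2$. If one of $p_x,p_y,p_z$ is scalar on $X$, the action is generated by one operator, so $\dim X=1$. When $\dim X=1$, let $i$ be the number of $p_x,p_y,p_z$ acting as $1$. Taking determinants in the lantern relation gives
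\begin{equation}\label{ij}
\alpha=q^{\,i-j}\ \text{ if }\dim X=1,\qquad \alpha^2=q^{\,3-2j}\ \text{ if }\dim X=2 .
\end{equation}

\emph{Case (I).} By \eqref{both} there is a factor with $p_{c_1}=p_{c_2}=1$. On it, \eqref{rule2} gives $p_x=1$ and $p_{c_3}=p_{c_4}=p_y=p_z$. So $(i,j)$ is $(1,2)$ or $(3,4)$. Hence $\alpha=q^{-1}$ and $\beta=1$. By \eqref{chain}, $q^6=1$.

There is also a factor with $p_{c_1}=1$ and $p_{c_2}=0$. On it, \eqref{rule2} gives $p_x=0$, and then $p_{c_3}p_{c_4}=0$. So the pattern $(1,0,0)$ occurs. Take a vector with this pattern for $(x,c_1,c_3)$. By \eqref{rule2} it is killed by all four $p_{c_r}$, so some factor has $j=0$. Now \eqref{ij} shows that $q$ has order at most $5$. Since $q^6=1$ and $q^2\ne1$, we get $q^3=1$.

\emph{Cases (II) and (IV).} Factors with $j\ge2$ exist by \eqref{both}. They are one-dimensional by \eqref{rule0}. So $\alpha$ is a power of $q$. In case (II), \eqref{chain} then gives $\alpha=1$.

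In case (IV), \eqref{chain} gives $\alpha^{10}=-1$, so $i-j$ is odd for every factor with $j\ge2$. By \eqref{rule0} there are two possibilities for such a factor:
\begin{itemize}
\item $j\ge3$, so $i=0$, $j=3$ and $\alpha=q$;
\item $j=2$, so $i\le2$, hence $i=1$ and $\alpha=q^{-1}$.
\end{itemize}
They cannot both arise, since $q\ne q^{-1}$. However, either one makes the pattern $(1,1,1)$ occur. This is clear for the first. For the second, \eqref{rule0} shows that the curve among $x,y,z$ with $p=1$ separates the two boundary curves with $p=1$. The pattern $(1,1,1)$ on $(c_1,c_2,c_3)$ gives a factor with $j\ge3$. On $(x,c_1,c_3)$ it gives, by \eqref{rule0}, a factor with $j=2$. So case (IV) is impossible.

\medskip\noindent\emph{Step 3: counting.}
In the remaining cases $q^3=1$, so $\tau=1/3$. Factors of types $0,1,2$ have dimensions $1,3,2$. Also $Z$, and hence $\nu$, takes the same value on types $0$ and $2$.

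Let $t_k$ be the rank of the product of the projections of a $k$-system, with $t_0=\dim W$. For $0\le k\le g-2$, choose a $k$-system in the complement of $Y$, and let $R$ be the product of its projections. Adding $a$, or $d$, or $e$, or the pair $(a,b)$ gives a system in $S$. Let $n_0,n_1,n_2$ count the factors of $RW$ of each type. Taking the traces of $1$, $p_a$, $p_ap_b$ and $\nu$ on $RW$ gives
\begin{equation}\label{count}
\begin{gathered}
t_k=n_0+3n_1+2n_2,\qquad t_{k+1}=n_1+n_2,\qquad t_{k+2}=n_2,\\
2t_{k+1}=\nu_2(n_0+2n_2)+3\nu_1n_1 .
\end{gathered}
\end{equation}
In case (III) this gives $n_0+4n_1=0$. For $k=0$ this is impossible, since type 1 occurs. So only (I) and (II) remain, and the assertion about the eigenvalues is proved.

Next consider the lantern \eqref{lantern} at $\partial$. There $(b,c,a')$ is a good triple, so $T_{a'}$ is scalar on the nonzero space $p_bp_cW$. A composition factor of this space under the twists of \eqref{lantern} is therefore one-dimensional. Hence $\theta$ is a power of $q$, and has order $3$. Lemma \ref{basic}(i), applied to joint eigenspaces, gives
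\begin{equation}\label{div}
3\mid t_k\qquad(0\le k\le g-2).
\end{equation}

\emph{Case (I).} Here $\beta=1$, so $w_k=t_k$. By \eqref{count}, $n_1=n_0+n_2$, and hence
\[
t_k-t_{k+1}=3(t_{k+1}-t_{k+2}).
\]
Put $\delta=t_{g-1}-t_g$, so that $t_k-t_{k+1}=3^{g-1-k}\delta$. We have $\delta>0$ because $t_0>t_1$. The inequality $n_1\ge n_2$ for $k=g-2$ gives $\delta\ge t_g$. By \eqref{div}, the number $t_{g-1}=t_{g-2}-3\delta$ is a multiple of $3$, and it is positive. Thus $2\delta\ge t_{g-1}\ge3$, so $\delta\ge2$.

It follows that $t_k\ge3^{g-k}$ for $k\le g-1$. Moreover, either $t_g\ge1$, or $\delta\ge3$ and $t_0>3^g$. In both cases $s(W)\ge\sum_{k=0}^g3^{g-k}$, as required.

\emph{Case (II).} By \eqref{count}, $n_1=2n_2$, so $t_{k+1}=3t_{k+2}$. Hence $t_k=3^{g-k}t_g$ for $1\le k\le g$, and $t_g\ge1$.

Since $\tau\ne0,1$, the relations (TL) allow just two simple $B$-modules. One is the character $\chi$ on which the projections vanish. The other is a two-dimensional module $\sigma$ on which they have rank one. Let $m_k$ be the multiplicity of $\sigma^{\boxtimes k}\boxtimes\chi^{\boxtimes(g-k)}$ as a composition factor of $W|_{B^g}$. By symmetry,
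\[
t_k=\sum_{r=0}^{g-k}\binom{g-k}{r}2^r\,m_{k+r}.
\]
Descending induction gives $m_k=t_g$ for all $k\ge1$. Hence $t_0\ge3^g-1$, and \eqref{div} improves this to $t_0\ge3^g$.

Finally, $t_1\le t_0/2$ by the description of $\chi$ and $\sigma$. Since $\alpha=1$, we get $w_1=t_0-t_1\ge t_0/2$. So $s(W)\ge3^{g+1}/2$.
\end{proof}

\section{Proof of Theorem \ref{C}}

Put $f(g)=\min\{3^g,4^{g-1}\}$.

\begin{proposition}\label{bound}
Let $W$ be charged of genus $g\ge2$.
\begin{enumerate}
\item[(a)] $\dim W\ge f(g)$.
\item[(b)] If $W$ has at most two twist eigenvalues, and $1$ is not among them, then $\dim W\ge4^{g-1}$.
\item[(c)] If the charge is $-1$ and the twist eigenvalues lie in $\{\pm1\}$, then $\dim W\ge6\cdot4^{g-2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
First let $g=2$. Parts (a) and (b) are Lemma \ref{basic}(iii). In (c) the dimension is even by Lemma \ref{basic}(i), so we must exclude $\dim W=4$. In that case $N_a\ne0$ by Lemma \ref{spin}. The composition factors of $W|_{B\times B}$ are symmetric under exchanging the handles. This leaves three possibilities.
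\begin{itemize}
\item There is one factor $\sigma\boxtimes\sigma$, with $\dim\sigma=2$. Then $\sigma(T_a)$ is not diagonalizable, which contradicts admissibility.
\item The factors are $\sigma\boxtimes\chi$ and $\chi\boxtimes\sigma$, with $\dim\sigma=2$ and $\dim\chi=1$. By the K\"unneth formula there are no nontrivial extensions between them. So $W|_B=\sigma\oplus\chi\oplus\chi$. Since $N_a\neq0$, the operator $\sigma(T_a)$ has a single eigenvalue.
\item All factors are characters. There are no nontrivial extensions between the characters $1$ and $-1$ of $B$. Indeed, the matrices $\left(\begin{smallmatrix}1&x\\0&-1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&y\\0&-1\end{smallmatrix}\right)$ satisfy the braid relation only if $x=y$.
\end{itemize}
In the last two cases, the generalized eigenspaces of $T_a$ are invariant under $T_b$ for every $b$ meeting $a$ once. By (G2) they are subrepresentations, contradicting Lemma \ref{basic}(ii).

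Now let $g\ge3$ and apply Lemma \ref{tri}. In case (L), $W$ has at least four charged composition factors of genus $g-1$. They inherit the hypotheses of (b) or (c) when these hold. Since $4f(g-1)\ge f(g)$, all three claims follow by induction. In case (TL) with $q=-1$, they follow from Lemma \ref{spin}. In case (C), and in case (TL) with $q\ne-1$, we have $\dim W\ge3^g$; for the latter use Proposition \ref{TL}. In these last two cases the twist eigenvalues do not satisfy the hypotheses of (b) or (c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Complexify $V$, and suppose some twist eigenvalue differs from $1$. We show that $\dim V\ge2h_0(g)-1$.

Sort the joint eigenvalues of a $g$-system by the position and value of their first entry different from $1$. By change of coordinates, the joint generalized eigenspace for $(1,\dots,1,\lambda)$, with $k$ ones, has dimension $w_k(V_\lambda)$. Therefore
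\begin{equation}\label{sum}
\dim V\ge\sum_{\lambda\ne1}s(V_\lambda).
\end{equation}

Suppose first that all twist eigenvalues are real, and so lie in $\{\pm1\}$. Put $W=V_{-1}$, which has genus $g-1$. Repeated use of Lemma \ref{basic}(ii) shows that $w_k(W)>0$ for $k\le g-2$. The corresponding joint generalized eigenspace is charged, of genus $g-1-k$ and charge $-1$. By Proposition \ref{bound}(c),
\[
\dim V\ge s(W)\ge1+\sum_{r=2}^{g-1}6\cdot4^{r-2}=2\cdot4^{g-2}-1\ge 2h_0(g)-1 .
\]

Now suppose there is a nonreal twist eigenvalue $\lambda$. Then $\bar\lambda$ is also one, and $s(V_{\bar\lambda})=s(V_\lambda)$. If at least three twist eigenvalues differ from $1$, then $\dim V\ge3f(g-1)\ge2h_0(g)$. So assume they all lie in $\{1,\lambda,\bar\lambda\}$, and put $W=V_\lambda$. By \eqref{sum} it suffices to prove $s(W)\ge h_0(g)$.

If $g=3$, then $\dim W\ge4=h_0(3)$. So let $g\ge4$. If $1$ is not a twist eigenvalue of $W$, Proposition \ref{bound}(b) gives $\dim W\ge4^{g-2}$. Otherwise $w_1(W)\ge f(g-2)$ by Proposition \ref{bound}(a), and we apply Lemma \ref{tri} to $W$.
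\begin{itemize}
\item In case (L), $w_0(W)\ge4f(g-2)$. Hence
\[
s(W)\ge5f(g-2)=\min\{5\cdot3^{g-2},\,5\cdot4^{g-3}\}\ge h_0(g).
\]
\item In case (C), $w_k(W)\ge3^{g-1-k}$ for $0\le k\le g-1$. Hence $s(W)\ge(3^g-1)/2$.
\item In case (TL), the twist eigenvalues are $1$ and a nonreal number, so $q\ne-1$. Proposition \ref{TL}, in genus $g-1$, gives $s(W)\ge(3^g-1)/2$.
\end{itemize}
This proves Theorem \ref{C}, and with it Theorem \ref{A}.
\end{proof}

\section{Sharpness: proof of Theorem \ref{B}}

Let $\omega$ be a primitive cube root of unity. Put $K=\Q(\omega)$, $\cO=\Z[\omega]$, $\pi=\sqrt{-3}$ and $G=\Sp(2g,\F_3)$. Invariant lattices in Weil representations were studied by Gow \cite{Gow} and Gross \cite{Gross}. We construct the ones we need directly.

We use the following standard properties of the Weil representation \cite{Gerardin}. The group $G$ acts on functions $\F_3^g\to K$ by unitary matrices with entries in $\cO[1/3]$. It preserves the spaces $U^+$ and $U^-$ of even and odd functions. These have dimensions $(3^g+1)/2$ and $(3^g-1)/2$, and a transvection acts on each with order $3$. The restriction to $\SL(2,\F_3)^g$ is a tensor product of one-variable Weil representations. In one variable, the quaternion group $Q_8\subset\SL(2,\F_3)$ acts trivially on odd functions. On even functions it acts by its two-dimensional irreducible representation $\sigma$, which is symplectic.

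Let $M$ be an $\cO$-lattice with a $G$-action and an invariant, positive definite, $\cO$-valued Hermitian form $(\ ,\ )$. Then $A=(M\otimes_\Z\R)/M$ is an abelian variety with Riemann form $\operatorname{Tr}_{K/\Q}\big((x,y)/\pi\big)$. The different of $K$ is $(\pi)$, so this polarization is principal if $M$ is self-dual. The mapping class group acts on $A$ through $G$. The diagonal action on the product of Teichm\"uller space with $A$ defines a family over $\M_{g,n}$. If transvections act with order $3$, this family is not standard, because twists act unipotently in standard families.

Taking any invariant integral lattice in $U^-$ proves the first assertion of Theorem \ref{B}.

For the other assertions, put $U=U^-$ if $g$ is odd. Put $U=U^+\oplus K$ if $g$ is even, with trivial action on $K$. Give $U$ one half of the standard Hermitian form. It suffices to find invariant self-dual lattices in $U$ over $\cO[1/3]$ and over the localization $\cO_{(\pi)}$. Their intersection is then an invariant self-dual $\cO$-lattice.

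\emph{Over $\cO[1/3]$.} For odd $g$, take the odd $\cO[1/3]$-valued functions. They have an orthonormal basis of functions $\delta_x-\delta_{-x}$.

For even $g$, let $M_1$ be the lattice of even $\cO[1/3]$-valued functions. Its dual is $M_1^\#=\{\phi\in M_1:\phi(0)\equiv0\bmod2\}$. The perfect group $G$ acts trivially on $M_1/M_1^\#\cong\F_4$. Hence
\[
\{(\phi,t)\in M_1\oplus\cO[1/3]:\ \phi(0)\equiv t\bmod 2\}
\]
is invariant. It has an orthonormal basis consisting of $(\delta_0,\pm1)$ and the vectors $(\delta_x+\delta_{-x},0)$ with $x\ne0$.

\emph{Over $\cO_{(\pi)}$.} In the summand $K$, the lattice $\cO_{(\pi)}$ is self-dual. It remains to treat $U'=U^-$ for odd $g$, and $U'=U^+$ for even $g$.

Choose a maximal invariant integral $\cO_{(\pi)}$-lattice $M\subset U'$, with dual $M^\#$. Then $\pi M^\#\subset M$. Indeed, if $M^\#/M$ had exponent $\pi^r$ with $r\ge2$, then $M+\pi^{r-1}M^\#$ would be a larger invariant integral lattice. Since $\bar\pi=-\pi$, the form $\pi\cdot(\ ,\ )$ induces a nondegenerate invariant skew-symmetric form on the $\F_3$-space $M^\#/M$.

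On the other hand, the restriction of $U'\otimes_K\C$ to $Q_8^g$ is $\bigoplus_I\sigma^{\boxtimes I}$. Here $I$ runs over the subsets of $\{1,\dots,g\}$ of even size. These summands are pairwise nonisomorphic, absolutely irreducible and orthogonal. They remain so modulo $\pi$, because $Q_8^g$ has order prime to $3$. So every $Q_8^g$-invariant bilinear form on a quotient of $M^\#/\pi M^\#$ is symmetric. Hence $M^\#/M=0$, and Theorem \ref{B} is proved. \qed

\section{Proof of Corollary \ref{D}}

(1) A unitary representation has all $N_a=0$, so it is admissible. If its dimension is less than $h_0(g)$, apply Theorem \ref{C} to the underlying real representation. Nonseparating twists are then unipotent and unitary, so they act trivially. By (G1) the representation is trivial. For $g\ge8$, the representation $U^-\otimes_K\C$ attains the bound.

\medskip
(2) By \cite{DPS}, the assertion holds for $h\le3\cdot2^{g-3}$. So assume $h>3\cdot2^{g-3}$, and in particular $h>g$. We show that every holomorphic map $F:\M_{g,n}\to\M_{h,m}$ is constant. By Theorem \ref{A}, the Jacobians of the image curves form a family $(J\otimes L)\times A_0$ with $L$ unimodular.

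Suppose $L\ne0$. Jacobians of smooth curves are indecomposable as polarized varieties, so $A_0=0$ and $L$ is indecomposable. Restrict to a punctured disc in $\M_{g,n}$ whose monodromy is a nonseparating twist. The resulting family of genus $h$ curves can be completed over the disc \cite{Imayoshi}. Its monodromy $1+N$ on homology is unipotent. So it has a semistable model with smooth total space \cite[Theorem 2.4]{DM}. Let $\Gamma$ be the dual graph of the central fibre.

By the Picard--Lefschetz formula, $H_1/\ker N$ with the form $\pm\langle N\cdot,\cdot\rangle$ is the cycle lattice $H_1(\Gamma;\Z)$. Computing the same form on $H\otimes L$ identifies it with $L$. The determinant of a cycle lattice is the number of spanning trees. So $\Gamma$ has exactly one spanning tree, and is a tree with loops attached. Thus $L\cong\Z^r$ with the standard form. Indecomposability gives $r=1$, so $h=g$, a contradiction.

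Hence $L=0$. By Torelli's theorem the underlying unmarked curve is a fixed curve $Y$. The monodromy of the unmarked family lies in $\operatorname{Aut}(Y)$ and acts trivially on $H_1(Y;\Z)$, so it is trivial. Each marked point therefore defines a holomorphic map $\M_{g,n}\to Y$. The group $\pi_1^{\rm orb}(\M_{g,n})$ is perfect, and $\pi_1(Y)$ has no nontrivial perfect subgroup. So each of these maps lifts to the unit disc. Bounded holomorphic functions on a connected quasiprojective variety are constant, so $F$ is constant. \qed

\end{document}
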